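\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\bfG}{\mathbf{G}}
\newcommand{\bG}{\breve G}
\newcommand{\bF}{\breve F}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\Ga}{\mathbb{G}_{\mathrm a}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Sht}{\mathrm{Sht}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ad}{Ad}
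\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Mant}{Mant}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Jacquet--Langlands transfer and endo-classes]{Local Jacquet--Langlands transfer and endo-classes for arbitrary reductive $p$-adic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We attach an endo-class to every irreducible representation of a reductive $p$-adic group, and prove that the Jacquet--Langlands transfer of discrete series characters preserves it. The endo-class is a conjugacy class of data over the maximal unramified extension. Concretely, if two discrete series of inner forms have non-orthogonal stable characters, then any two characters of geometric origin that they contain intertwine over that extension.
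For $\GL_n$, the invariance of endo-classes is a theorem of S\'echerre--Stevens and Dotto. We make no assumption on the group, its ramification or $p$, and we do not use the local Langlands correspondence. The key ingredient is a disjointness theorem of Deligne--Lusztig type for the cohomology of local shtuka spaces.
\end{abstract}

\maketitle

\section*{Introduction}
Let $F$ be a finite extension of $\bbQ_p$, let $\bfG$ be a connected reductive group over $F$, and let $\bfG'$ be an inner form. The discrete series of $\bfG(F)$ and $\bfG'(F)$ are expected to fall into packets which correspond by an identity of characters. Representations are constructed from compact open subgroups, however, so one wants to know what this correspondence does to the inducing data.

For regular supercuspidal representations of inner forms of $\GL_n$ the answer is given by Bushnell--Henniart \cite{BH} and, in Kaletha's language, by Tokimoto \cite{To}. The pair $(\mathbf S,\xi)$ is sent to $(\mathbf S,\xi\nu)$ for an explicit tamely ramified character $\nu$. In particular the wild part of the datum does not change. For all discrete series of inner forms of $\GL_n$, this last assertion is the invariance of endo-classes, conjectured in \cite{BSS} and proved by S\'echerre--Stevens \cite{SeSt} and Dotto \cite{Do}. In this paper we prove a theorem of this kind for every reductive group and every $p$.

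Let $\bF$ be the completed maximal unramified extension of $F$. The group $\bG=\bfG(\bF)=\bfG'(\bF)$ carries two Frobenius maps. Consider a connected open pro-unipotent subgroup of $\bG$ together with a multiplicative local system on it. If this \emph{pair} is stable under one of the Frobenius maps, it gives a character of a compact open subgroup of $\bfG(F)$ or of $\bfG'(F)$, and we call it \emph{rational}. Two pairs are \emph{compatible} if the local systems agree on the identity component of the intersection, and they \emph{intertwine} if they have compatible conjugates. Two rational pairs occurring in one irreducible representation always intertwine.

We write $\Theta^{\st}_{\pi'}$ for the average of the character of $\pi'$ over elliptic stable conjugacy classes. Discrete series $\pi$ of $\bfG(F)$ and $\pi'$ of $\bfG'(F)$ are \emph{stably related} if $\Theta_\pi$ and $\Theta_{\pi'}^{\st}$ are not orthogonal on the elliptic set. For $\GL_n$ this says that they correspond under Jacquet--Langlands. Whenever the local Langlands correspondence and its endoscopic character identities are known, it says that they have the same $L$-parameter.

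\begin{thm}[Theorem \ref{thm:main}] \label{thm:intro}
Let $\pi$ and $\pi'$ be stably related discrete series of $\bfG(F)$ and $\bfG'(F)$. Then every rational pair occurring in $\pi$ is compatible with a $\bfG_{\ad}(\bF)$-conjugate of every rational pair occurring in $\pi'$.
\end{thm}

Behind this statement is an invariant. We single out certain pairs, the \emph{semisimple chains}, by a closed orbit condition. Every irreducible representation $\pi$ contains one, and intertwining is an equivalence relation on them (Theorem \ref{thm:endo}). We call the resulting class $\fe(\pi)$ the \emph{endo-class} of $\pi$. The set of endo-classes depends only on $\bG$, so it is common to all the groups $\bfG_b$ with $b$ basic.

\begin{thm}[Theorems \ref{thm:transfer} and \ref{thm:main}] \label{thm:intro2}
Let $b$ be basic and let $\pi'$ be an irreducible representation of $\bfG_b(F)$. On the elliptic set of $\bfG(F)$, the function $\Theta^{\st}_{\pi'}$ is a finite linear combination of irreducible characters of endo-class $\fe(\pi')$. In particular, stably related discrete series of $\bfG(F)$ and $\bfG_b(F)$ have the same endo-class.
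\end{thm}

The case $b=1$ says that the endo-class is constant on discrete $L$-packets.

Let us comment on earlier work beyond $\GL_n$. For tame groups and large $p$, Fintzen--Kaletha--Spice \cite{FKS} prove the character identities between inner forms for Kaletha's supercuspidal packets. For tame groups, Dat--Fintzen \cite{DF} parametrize the blocks over $\overline{\bbZ}[1/p]$, and Cotner--Feng \cite{CF} compute the inertial Fargues--Scholze parameters of Yu's representations. All of these rest on Yu's construction, which is not exhaustive in general. The recent preprints \cite{T1,T2} construct types for all Bernstein components of a given group, for any $p$. They select representations by asking that certain directions in the building have opposites. Lemma \ref{lem:git}\,(1) shows that our semisimple chains satisfy a geometric condition of this kind, and Sections \ref{sec:exist} and \ref{sec:unique} should be seen as a geometric counterpart of part of that theory. We do not use its results. As far as we know, no comparison of types across inner forms was available in the present generality.

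We should also say what is not proved. The endo-class is the wild part of a representation. We do not determine the depth-zero part of the transfer, and hence no analogue of the character $\nu$. We do not carry out the comparison of our endo-classes with those defined by simple characters. The field $F$ has characteristic zero throughout.

We now outline the proof. By Hansen--Kaletha--Weinstein \cite{HKW}, the cohomology of local shtuka spaces acts on elliptic characters by weighted sums over stable classes. Following an idea of Fu \cite{Fu}, we express the stable average through these operators. It then suffices to show that two pairs which occur together in this cohomology intertwine (Theorem \ref{thm:disjoint}). This is an analogue of \cite[Theorem 6.2]{DL}, and we use the homotopy argument of that paper.

A local shtuka has an \'etale end, where $\bfG(F)$ acts, and a crystalline end, where $\bfG_b(F)$ acts. We fix the underlying bundle with its level structures at both ends and let only the Frobenius vary. The automorphism group of the bundle acts on the space of Frobenii, and this forces the two local systems to agree on it. The difficulty is that the level structure at the \'etale end need not be integral, and then the automorphism group is too small. The closed orbit condition is exactly what rules this out, by the valuative criterion.

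The paper is organized as follows. Section \ref{sec:notation} fixes notation, and Section \ref{sec:review} reviews multiplicative local systems and the theorem of \cite{HKW}. In Section \ref{sec:main} we define endo-classes and state the results. Section \ref{sec:prelim1} develops the theory of chains, and Section \ref{sec:prelim2} proves the disjointness theorem. The main theorem is proved in Section \ref{sec:proof}. Appendix \ref{sec:app} gives the presentation of shtuka spaces used in Section \ref{sec:prelim2}.

\setcounter{tocdepth}{1}
\tableofcontents

\section{Notation and conventions} \label{sec:notation}

\begin{description}
\item[Fields and groups]
Let $k$ be the residue field of $F$, $\varpi$ a uniformizer, $\Gamma_F$ the absolute Galois group and $\sigma$ the Frobenius of $\bF$. We view $\bG$ as the group of $\bar k$-points of the loop group of $\bfG$. Schemes in characteristic $p$ are perfect, and ``algebraic'' and ``of finite type'' are meant up to perfection. Theorems on algebraic group actions apply after choosing models of finite type. We write $K^\circ$ for the identity component of $K$. For basic $b\in\bG$ we put $\sigma_b=\Ad(b)\circ\sigma$, so that $\bfG_b(F)=\bG^{\sigma_b}$.

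\item[Filtrations]
Let $\calB$ be the reduced building of $\bG$. For $x\in\calB$, let $P_x$ be the parahoric subgroup, $P_x^+$ its pro-unipotent radical and $\bar P_x=P_x/P_x^+$. Let $P_{x,r}$ $(r>0)$ be the Moy--Prasad subgroups, formed with the minimal congruent filtration on tori \cite[Chapter 13]{KP}. They are connected and normal in $P_x$, they have the usual product decomposition into root subgroups and a toral part, and $[P_x^+,P_{x,r}]\subset P_{x,r+}$. The \emph{levels} at $x$ are the $r$ with $P_{x,r}\ne P_{x,r+}$; they form a discrete periodic set.

If $z$ is close to $x$, then $P_x^+$ fixes $z$ and $P_x^+\subset P_z^+\subset P_z\subset P_x$. Moreover each $P_{x,r}$ is then some $P_{z,r'}$, with $|r-r'|$ uniformly small.

\item[Cocharacters]
The maximal tori of $P_x$ are the groups of Teichm\"uller points of the maximal $\bF$-split tori whose apartment contains $x$. So a cocharacter $\lambda$ of $P_x$ defines opposite parabolic subgroups $M_\lambda N_\lambda$ and $M_\lambda N^-_\lambda$ of $\bG$, where $\lambda$ has positive weights on $N_\lambda$. It also defines a line $x+\bbR\lambda$. We orient it so that $N_\lambda\cap P_{x+c\lambda,r}$ grows with $c$. The group $M_\lambda\cap P_{x+c\lambda,r}$ does not depend on $c$. We write $\bar\lambda$ for the image of $\lambda$ in $\bar P_x$.

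\item[Coefficients]
Representations are smooth. Coefficient rings $\Lambda$ are algebras over $\bbZ[1/p,\mu_{p^\infty}]$, and we fix an isomorphism $\bbQ_p/\bbZ_p\simeq\mu_{p^\infty}$. Unless stated otherwise $\Lambda=\bbC$. We fix an odd prime $\ell\neq p$ and an isomorphism $\bbC\simeq\overline{\bbQ}_\ell$.

\item[Characters]
``Elliptic'' means strongly regular elliptic. Let $\pi'$ be a representation of finite length of an inner form $\bfG'(F)$ and let $\gamma\in\bfG(F)$ be elliptic. Then $\Theta^{\st}_{\pi'}(\gamma)$ is the average of $\Theta_{\pi'}$ over the finite non-empty set of conjugacy classes of $\bfG'(F)$ stably conjugate to $\gamma$. Discrete series have unitary central characters. Two of them are \emph{stably related} if they have the same central character and the elliptic inner product $\langle\Theta_\pi,\Theta^{\st}_{\pi'}\rangle$ on $\bfG(F)$ is non-zero.
\end{description}

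\section{Multiplicative local systems and local shtukas} \label{sec:review}

\subsection{Serre duality}
For a connected unipotent group $K$, let $K^*$ be the group of central extensions of $K$ by $\bbQ_p/\bbZ_p$, or equivalently of multiplicative local systems on $K$. We write it additively. For pro-unipotent groups we take the limit over the algebraic quotients by connected subgroups. We use the following facts from \cite[\S7 and Appendix A]{Bo} and \cite[\S3]{BD}.

\begin{enumerate}
\item[(S1)] $K^*$ is a commutative unipotent group scheme. For $H\subset K$ connected and normal, $0\to(K/H)^*\to K^*\to H^*$ is exact. On connected commutative groups, $*$ is an exact duality which preserves dimension, and the dual of a homomorphism with finite kernel is surjective.
\item[(S2)] Let $H$ be a connected subgroup of connected groups $A$ and $B$, with $[A,B]\subset H$. Let $\calL\in H^*$ be invariant under $A$ and $B$. The pullback of $\calL$ by the commutator defines the \emph{commutator homomorphism} $A/H\to(B/H)^*$. If $\calL'\in B^*$ extends $\calL$, it sends $a$ to $a\calL'-\calL'$.
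\item[(S3)] If $[A,A]\subset H\subset A$, then $\calL\in H^*$ extends to $A$ if and only if its pullback to $A\times A$ by the commutator is trivial.
\item[(S4)] If $K$ is defined over a finite field $k'$, then $\calL\in K^*(k')$ gives a character of $K(k')$, and $\calL$ is recovered from it as a pushout of the Lang torsor. For commutative $K$ every character arises in this way.
\end{enumerate}

\begin{lem} \label{lem:ext}
Let $[A,A]\subset H\subset A$ be connected and assume that $\calL\in H^*$ extends to $A$. Let $f\colon K\to A$ be a homomorphism with $K$ connected, and let $\calM\in K^*$ agree with $f^*\calL$ on $f^{-1}(H)^\circ$. Then $\calL$ has an extension $\calL'$ to $A$ with $f^*\calL'=\calM$.
\end{lem}
\begin{proof}
For any extension $\calL'$, the difference $\calM-f^*\calL'$ lies in $(K/f^{-1}(H)^\circ)^*$. The map $K/f^{-1}(H)^\circ\to A/H$ has finite kernel. Hence its source is commutative and its dual is surjective, and we can correct $\calL'$.
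\end{proof}

A \emph{pair} $\fq=(K,\calM)$ consists of a connected closed subgroup $K$ of some $P_v^+$ and an element $\calM\in K^*$. It is \emph{open} if $K$ contains some $P_{v,r}$. Two pairs are \emph{compatible} if their local systems agree on the identity component of the intersection of their groups. They \emph{intertwine} if one is compatible with a $\bG$-conjugate of the other.

A pair is \emph{rational} (for $\bfG$) if it is open and $\sigma$-stable. It then gives a character $\chi_\fq$ of $K^\sigma$ and an idempotent $e_\fq$ in the Hecke algebra of $\bfG(F)$. It \emph{occurs} in a representation $V$ if $e_\fq V\ne0$. By (S4), for rational pairs and $g\in\bfG(F)$,
\begin{equation} \label{eq:rat}
e_{\fq}\,g\,e_{\fq'}\neq0\quad\Longrightarrow\quad\text{$\fq$ and $g\fq'$ are compatible.}
\end{equation}

\subsection{The theorem of Hansen--Kaletha--Weinstein}
Let $b$ be basic. Let $\mu$ be a dominant cocharacter with $b\in B(\bfG,\mu)$; this condition only prescribes the image of $\mu$ in $\pi_1(\bfG)_{\Gamma_F}$. Let $\Sht_{\le\mu}$ be the moduli space of local shtukas at infinite level \cite[\S23]{SW}, over a completed algebraic closure $C$ of $\bF$. The group $\bfG(F)\times\bfG_b(F)$ acts on it. It is stratified by the loci $\Sht_{\nu}$ where the modification has type exactly $\nu$. The Satake complex $\calS_\mu$ has constant cohomology sheaves on each stratum.

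For $K\subset\bfG(F)$ open and pro-$p$, the complex $R\Gamma_c(\Sht_{\le\mu}/K,\calS_\mu)$ is a compact object of the derived category of smooth $\bbZ_\ell$-representations of $\bfG_b(F)$. If $\pi'$ has finite length, then
\[
\varinjlim_K R\Hom_{\bfG_b(F)}\bigl(R\Gamma_c(\Sht_{\le\mu}/K,\calS_\mu),\pi'\bigr)
\]
has cohomology of finite length. For both facts see \cite[\S IX.3]{FS}. We write $\Mant_\mu(\pi')$ for the Euler characteristic, a virtual representation of $\bfG(F)$.

Let $\gamma\in\bfG(F)$ be elliptic with centralizer $\mathbf T$. The conjugacy classes $\gamma'$ of $\bfG_b(F)$ stably conjugate to $\gamma$ are in bijection, by an invariant $\mathrm{inv}(\gamma,\gamma')$, with the fibre of $X_*(\mathbf T)_{\Gamma_F}\to\pi_1(\bfG)_{\Gamma_F}$ over the image of $\mu$. Let $r_\mu$ be the representation of $\widehat\bfG$ of highest weight $\mu$.

\begin{thm}[{\cite[\S3.2 and Theorem 6.5.2]{HKW}}] \label{thm:HKW}
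For elliptic $\gamma$ we have
\[
\Theta_{\Mant_\mu(\pi')}(\gamma)=\pm\sum_{\gamma'}\Theta_{\pi'}(\gamma')\sum_{\substack{\nu\in X_*(\mathbf T)\\ \nu\mapsto\mathrm{inv}(\gamma,\gamma')}}\dim r_\mu[\nu],
\]
where the sign depends only on $\mu$.
\end{thm}

\section{Main theorem} \label{sec:main}

\subsection{Chains}
Fix $x\in\calB$. A \emph{chain at $x$ down to $r$} is a pair $\fc_r=(H_r,\calL_r)$ with $H_r\subset P_{x,r}$, obtained by the following descending induction. It is a canonical form of the construction of admissible pairs in \cite{Bo,BD}. We write $Q_r$ for the stabilizer of $\fc_r$ in $P_x$ and put
\[
Q^u_r=(Q_r\cap P_x^+)^\circ,\qquad J_r=(Q_r\cap P_{x,r})^\circ .
\]
The induction preserves the following property:
\begin{equation} \label{eq:heis}
[Q_r^u,J_r]\subset H_r,\quad\text{and}\quad J_r/H_r\to(J_r/H_r)^*\ \text{is an isogeny.}
\end{equation}
We start from $\fc_r=(P_{x,r},0)$ for some large $r$.

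Let $r$ be a level, and suppose that $\fc_{r+}$ is given. Put $J=(Q_{r+}\cap P_{x,r})^\circ$. Let $J'$ be the identity component of the kernel of the commutator homomorphism $J\to(J_{r+}/H_{r+})^*$. It is normal in $Q_{r+}$. By \eqref{eq:heis} we have $J=J_{r+}J'$ and $(J'\cap J_{r+})^\circ=H_{r+}$. The connected group $[Q^u_{r+},J']$ lies in $J'\cap P_{x,r+}$, hence in $H_{r+}$. Thus $[Q^u_{r+},J]\subset H_{r+}$.

Let $H_r$ be the identity component of the kernel of $J\to(J/H_{r+})^*$. By (S3), the scheme
\[
\bbA_r=\{\text{extensions of $\calL_{r+}$ to $H_r$}\}
\]
is a torsor under $(H_r/H_{r+})^*$, and $Q_{r+}$ acts on it. We choose any $\calL_r\in\bbA_r$. Since $(H_r\cap P_{x,r+})^\circ=H_{r+}$, the pair $\fc_r$ determines $\fc_{r+}$, and $Q_r$ is the stabilizer of $\calL_r$ in $Q_{r+}$. The commutator pairing is skew-symmetric, so $J$ fixes $\calL_r$. Hence $J_r=J$, and \eqref{eq:heis} holds for $r$.

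A \emph{chain} $\fc=(H,\calL)$ is a chain down to the smallest level. We write $Q,Q^u,J$ for its groups and $\fc_r$ for its truncations.

\begin{lem} \label{lem:chain}
\begin{enumerate}
\item Two compatible chains at $x$ down to $r$ are equal.
\item Every pair is compatible with some chain at $x$.
\item If $x\in\calB^\sigma$, every representation $V$ of $\bfG(F)$ is the sum of the spaces $e_\fc V$ over the rational chains $\fc$ at $x$.
\end{enumerate}
\end{lem}
\begin{proof}
All three follow by descending induction. For (1), note that $H_r$ depends only on $\fc_{r+}$. For (2), use Lemma \ref{lem:ext}. For (3), let $\fc_{r+}$ be rational. By Lang's theorem and (S4), the points of $\bbA_r^\sigma$ give all the extensions of $\chi_{\fc_{r+}}$ to $H_r^\sigma$, and there is at least one. So $e_{\fc_{r+}}$ is the sum of the corresponding idempotents.
\end{proof}

\begin{defn}
A chain is \emph{closed at $r$} if the orbit $Q_{r+}\calL_r$ is closed in $\bbA_r$. It is \emph{closed down to $r$} if it is closed at all levels $\ge r$, and \emph{semisimple} if it is closed at all levels.

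Let $\fc$ be semisimple, let $T$ be a maximal torus of $Q$ and let $M\subset\bG$ be the centralizer of $T$. The \emph{core} of $\fc$ is the Levi subgroup $M$ together with the pair $(H\cap M,\calL|_{H\cap M})$. It is well defined up to conjugacy.
\end{defn}

At the highest level where $\calL_r\neq0$, closedness says that a character of $P_{x,r}/P_{x,r+}$ has a closed $\bar P_x$-orbit.

\begin{thm} \label{thm:endo}
\begin{enumerate}
\item Two semisimple chains intertwine if and only if their cores are $\bG$-conjugate. We call the resulting equivalence classes \emph{endo-classes}.
\item Every non-zero $\Lambda$-representation $V$ of $\bfG(F)$ contains a rational semisimple chain. We have $V=\bigoplus_\fe V_\fe$, where $V_\fe$ is generated by the $e_\fc V$ for the rational semisimple chains $\fc$ of endo-class $\fe$. In particular, an irreducible representation $\pi$ has a unique endo-class $\fe(\pi)$.
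\item Let $b$ be basic and let $\pi,\pi'$ be irreducible representations of $\bfG(F),\bfG_b(F)$. Then $\fe(\pi)=\fe(\pi')$ if and only if every rational pair occurring in $\pi$ intertwines every rational pair occurring in $\pi'$.
\end{enumerate}
\end{thm}

Part (3) shows that no finer invariant can be detected by intertwining over $\bF$. We prove Theorem \ref{thm:endo} in Section \ref{sec:prelim1}.

\subsection{Main theorem}

\begin{thm} \label{thm:transfer}
Let $b$ be basic and let $\pi'$ be an irreducible representation of $\bfG_b(F)$. There are finitely many irreducible representations $\pi_i$ of $\bfG(F)$, with the same central character and endo-class as $\pi'$, and numbers $c_i\in\bbC$, such that $\Theta^{\st}_{\pi'}=\sum_i c_i\Theta_{\pi_i}$ on the elliptic set of $\bfG(F)$.
\end{thm}

\begin{thm} \label{thm:main}
\begin{enumerate}
\item Let $b$ be basic. Stably related discrete series of $\bfG(F)$ and $\bfG_b(F)$ have the same endo-class.
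\item Let $\Phi$ and $\Phi'$ be finite linear combinations of discrete series characters of $\bfG(F)$ and $\bfG_b(F)$ with a fixed central character. Assume that $\Phi(\gamma)=\Phi'(\gamma')$ for all stably conjugate elliptic $\gamma,\gamma'$. Then, for every endo-class $\fe$, the same identity holds for the subsums $\Phi_\fe,\Phi'_\fe$ over the representations of endo-class $\fe$.
\item Let $\bfG'$ be any inner form of $\bfG$, identified with $\bfG$ over $\bF$ by an inner twist. Let $\pi,\pi'$ be stably related discrete series of $\bfG(F),\bfG'(F)$. If rational pairs $\fq,\fq'$ occur in $\pi,\pi'$, then $\fq$ is compatible with a $\bfG_{\ad}(\bF)$-conjugate of $\fq'$.
\end{enumerate}
\end{thm}

\section{Preliminaries I} \label{sec:prelim1}

\subsection{Pairs compatible with a common chain}
The next lemma is stated in the generality needed in Section \ref{sec:trans}. Until then we only use its corollary.

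\begin{lem} \label{lem:link}
Let $\fc=(H,\calL)$ be a chain at $x$ down to $r$, and put $J=J_r$. Let $\Gamma$ be $P_{x,r}$ or $\bG$, and let $\Gamma_\fc$ be the stabilizer of $\fc$ in $\Gamma$. Assume the following, which is automatic for $\Gamma=P_{x,r}$:
\begin{itemize}
\item if $g\in\Gamma$ and $g\fc$ is compatible with $\fc$, then $g\in\Gamma_\fc$;
\item every connected pro-unipotent subgroup of $\Gamma_\fc$ lies in $J$.
\end{itemize}
For $i=1,2$, let $K_i$ be a possibly disconnected pro-unipotent group with a central extension $\calM_i$ by $\bbQ_p/\bbZ_p$. Let $f_i\colon K_i\to\Gamma$ be a homomorphism such that $K_i/f_i^{-1}(H)^\circ$ is of finite type and $\calM_i=f_i^*\calL$ on $f_i^{-1}(H)^\circ$. Assume that these data are defined over a finite field.

Then there are a finite field $k'$ and $g\in J(k')$ such that the characters $\chi_i$ of $K_i(k')$ satisfy $\chi_1(a_1)=\chi_2(a_2)$ whenever $f_1(a_1)=gf_2(a_2)g^{-1}$.
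\end{lem}
\begin{proof}
Put $K_i'=f_i^{-1}(\Gamma_\fc)$ and $A_i=f_i(K_i'^\circ)H\subset J$. The commutator pairing of $\calL$ becomes trivial on $K_i'^\circ\times K_i'^\circ$, where it is that of $\calM_i$. So $A_i/H\to(A_i/H)^*$ has finite image, and is zero. By (S3) and Lemma \ref{lem:ext}, $\calL$ has an extension $\calL_i$ to $A_i$ which pulls back to $\calM_i$.

By \eqref{eq:heis}, $J$ acts transitively on the extensions of $\calL$ to $(A_1\cap A_2)^\circ$. After conjugating $f_2$ by an element of $J$, we may therefore assume that $\calL_1=\calL_2$ there. Consider the group
\[
\Delta=\{(a_1,a_2)\in K_1'\times K_2'\mid h:=f_1(a_1)^{-1}f_2(a_2)\in H\}.
\]
The multiplicative local system $a_1^*\calM_1+h^*\calL-a_2^*\calM_2$ is trivial on $\Delta^\circ$. Hence it is geometrically trivial on each of the finitely many components of $\Delta$. We can thus choose $k'$ so that its character is trivial on $\Delta(k')$.

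We work over $k'$. Let $e$ be the idempotent of $\fc$. Let $e_i$ and $e_i'$ be the pushforwards by $f_i$ of the idempotent measures of $\chi_i$ on $K_i(k')$ and on $K_i'(k')$. By \eqref{eq:rat}, $ege=0$ unless $g\in\Gamma_\fc$, and then $g$ commutes with $e$. So $ee_ie$ is a positive multiple of $ee_i'=e_i'e$. By the choice of $k'$, the function $e_1'ee_2'$ is positive at $1$. Therefore $e_1ee_2\neq0$, and $e_1ge_2\ne0$ for some $g\in H(k')$. This gives the assertion.
\end{proof}

\begin{cor} \label{cor:link}
Let $\fq_1,\fq_2$ be pairs compatible with a chain at $x$ down to $r$. Then, for some $u\in P_{x,r}$, the restrictions of $\fq_1$ and $u\fq_2$ to $P_{x,r}$ are compatible. If one of the two groups lies in $P_{x,r}$, then $\fq_1$ and $u\fq_2$ are compatible.
\end{cor}
\begin{proof}
Intersect with $P_{x,r}$ and divide by a deep congruence subgroup, so that everything is defined over a finite field. Then apply Lemma \ref{lem:link} and (S4).
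\end{proof}

\subsection{Cocharacters}
The group $Q^u_{r+}$ acts trivially on $H_r/H_{r+}$, so it acts on $\bbA_r$ by translations. Let $\bar\bbA_r$ be the quotient. It is an affine variety with an action of $\bar Q_{r+}=Q_{r+}/Q_{r+}^u$. The orbit of $\calL_r$ is closed if and only if that of its image $\bar\calL_r$ is, and $\bar Q_r$ maps onto the stabilizer of $\bar\calL_r$ with finite kernel. A closed orbit of a reductive group on an affine variety has reductive stabilizers \cite{Ri}. By induction we obtain:
\begin{equation} \label{eq:red}
\text{if a chain is closed down to $r$, then $\bar Q_r^\circ$ is reductive.}
\end{equation}

Let $\lambda$ be a cocharacter of $P_x$, and drop it from the notation $M_\lambda,N_\lambda,N^-_\lambda$. A $\lambda$-stable connected subgroup $K\subset P_x^+$ is the product of the connected groups $K\cap N^-$, $K\cap M$ and $K\cap N$. An element of $K^*$ is $\lambda$-invariant if and only if it is trivial on the first and the third factor, as one sees by contracting them. For a $\lambda$-invariant pair $\fq$ we write $\fq^M$ for its restriction to $K\cap M$. Then
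\begin{equation} \label{eq:inv}
\text{$\lambda$-invariant pairs $\fq,\fq'$ are compatible}\iff\text{$\fq^M,\fq'^M$ are compatible.}
\end{equation}

Suppose that $\lambda$ fixes $\fc_{r+}$. Restriction to the three factors of $H_r$ identifies $\bbA_r$ with the product of two commutative groups, on which $\lambda$ has weights of opposite signs, and the fixed locus $\bbA_r^\lambda$. The limit $\lim_{t\to0}\lambda(t)\calL_r$ exists if and only if $\calL_r$ is trivial on $H_r\cap N$.

\begin{lem} \label{lem:levi}
The map $\fc_r\mapsto\fc_r^M$ is a bijection from the $\lambda$-invariant chains at $x$ down to $r$ to the chains of $M$ at $x$ down to $r$. The stabilizer of $\fc_r^M$ in $M\cap P_x$ is $Q_r\cap M$. The chain $\fc_r$ is closed down to $r$ if and only if $\fc_r^M$ is.
\end{lem}
\begin{proof}
We use descending induction. The commutator homomorphism is $\lambda$-equivariant, so the group attached to $\fc_{r+}^M$ at level $r$ is $H_r\cap M$. Restriction identifies $\bbA_r^\lambda$ with the space of extensions for $M$, equivariantly for $Q_{r+}\cap M$. This gives the first two assertions.

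For the third, we use Luna's criterion. If a torus in a reductive group fixes a point of an affine variety, then the orbit of that point is closed if and only if its orbit under the centralizer of the torus is closed \cite[\S5]{BHMR}. By \eqref{eq:red} this applies to $\bar Q_{r+}$ and $\bar\bbA_r$.
\end{proof}

Part (1) of the next lemma is an analogue of Serre's complete reducibility \cite{Ser}.

\begin{lem} \label{lem:git}
Let $\fc_r$ be a chain at $x$ down to $r$ which is closed at all levels $>r$.
\begin{enumerate}
\item Suppose that it is closed at $r$ and compatible with $(N_\lambda\cap P_{x,r},0)$, for a cocharacter $\lambda$ of $P_x$. Then $\fc_r$ is fixed by an $(N_\lambda\cap P_x)$-conjugate of $\lambda$.
\item Suppose that it is not closed at $r$. Then there is a cocharacter $\lambda$ of $Q_{r+}$ such that $\lim_{t\to0}\lambda(t)\calL_r$ exists and has a closed orbit. If $x$ and $\fc_r$ are rational, we can take $\bar\lambda$ rational. No $P_x^+$-conjugate of $\fc_r$ is fixed by an $(M_\lambda N_\lambda\cap P_x)$-conjugate of $\lambda$.
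\end{enumerate}
\end{lem}
\begin{proof}
(1) By induction we may assume that $\lambda$ fixes $\fc_{r+}$; the conjugation does not change $N_\lambda$. Then $\lim\lambda(t)\calL_r$ exists and lies in the orbit of $\calL_r$. For a reductive group, a limit which lies in the orbit is reached by the unipotent radical of the parabolic subgroup of $\lambda$ \cite[Theorem 3.3]{BMRT}. So, after conjugating by $Q_{r+}\cap N_\lambda$, we may assume that $\lambda$ fixes $\bar\calL_r$. Now $\calL_r$ differs from its limit by a translation of positive weight coming from $Q^u_{r+}$, hence from $Q_{r+}^u\cap N_\lambda$.

(2) Kempf's theorem \cite{Kem} gives a cocharacter of $\bar Q_{r+}$ driving $\bar\calL_r$ into a closed orbit, and a rational one if the data are rational. Lift it to $Q_{r+}$. The component of $\calL_r$ of negative weight is a translation coming from $Q^u_{r+}$. After conjugating the lift by $Q^u_{r+}$, the limit exists in $\bbA_r$.

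Suppose that the last assertion fails. Then $Q_r$ has a cocharacter $\lambda'$ such that $\bar\lambda'$ is conjugate to $\bar\lambda$ under the parabolic subgroup of $\bar P_x$ defined by $\bar\lambda$. So $\lambda$ and $\lambda'$ define the same parabolic subgroup of $\bar Q_{r+}^\circ$. For some $n$ in its unipotent radical, $n\lambda'n^{-1}$ commutes with $\lambda$. In $\bar P_x$ these two cocharacters agree modulo a unipotent group, so they are equal. Hence $\lim\lambda(t)\bar\calL_r=n\bar\calL_r$ lies in the orbit of $\bar\calL_r$. This is a contradiction.
\end{proof}

\subsection{Existence} \label{sec:exist}
The following argument is modelled on the existence of minimal $K$-types in \cite{MP}.

\begin{prop} \label{prop:exist}
Every non-zero $\Lambda$-representation $V$ of $\bfG(F)$ contains a rational semisimple chain.
\end{prop}
\begin{proof}
For a chain $\fc$, let $\rho(\fc)$ be the largest level at which it is not closed, or $0$ if it is semisimple. Let $\rho_0$ be the infimum of $\rho(\fc)$ over the rational chains occurring in $V$, at all points of $\calB^\sigma$.

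We first show that the infimum is attained. Take chains $\fc^n$ at points $x_n$ with $\rho(\fc^n)\to\rho_0$. As $\bfG(F)$ acts cocompactly on $\calB^\sigma$, we may assume that $x_n\to x$. Fix $n$ so large that, for each level $s>\rho_0$ at $x$, we have $P_{x,s}=P_{x_n,s'}$ with $s'>\rho(\fc^n)$. By Lemma \ref{lem:chain}\,(3) there is a rational chain $\fc$ at $x$ with $e_\fc e_{\fc^n}V\neq0$. It is compatible with $\fc^n$.

Suppose that $s=\rho(\fc)>\rho_0$, and take $\lambda$ as in Lemma \ref{lem:git}\,(2). Then $\fc_s$ is compatible with $(N_\lambda\cap P_{x,s},0)$. By Corollary \ref{cor:link}, so is $u\fc^n_{s'}$ for some $u\in P_{x,s}$. Two parabolic subgroups of $\bar P_x$ share a maximal torus, so some $(M_\lambda N_\lambda\cap P_x)$-conjugate of $\lambda$ is a cocharacter of $P_{x_n}$. By Lemma \ref{lem:git}\,(1) at $x_n$, another such conjugate $\lambda'$ fixes $u\fc^n_{s'}$.

By Lemmas \ref{lem:chain}\,(2) and \ref{lem:levi} and by \eqref{eq:inv}, some $\lambda'$-invariant chain at $x$ down to $s$ is compatible with $u\fc^n_{s'}$. The chain $u\fc_s$ is also compatible with $u\fc^n_{s'}$. By Corollary \ref{cor:link} and Lemma \ref{lem:chain}\,(1), these two chains at $x$ are $P_{x,s}$-conjugate. This contradicts Lemma \ref{lem:git}\,(2). Hence $\rho(\fc)=\rho_0$.

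Now suppose that $r=\rho_0>0$. Take $\lambda$ as in Lemma \ref{lem:git}\,(2) with $\bar\lambda$ rational, and put $z=x+\epsilon\lambda$ for small $\epsilon>0$. This point depends only on $\bar\lambda$, so $z\in\calB^\sigma$. We have
\[
P_{z,r}=P_{x,r+}\cdot(M_\lambda N_\lambda\cap P_{x,r}).
\]
Let $\fc^0$ be the limit of $\fc_r$ under $\lambda$. It is $\lambda$-invariant and closed down to $r$, and it agrees with $\fc_r$ on $(H_r\cap P_{z,r})^\circ$. Let $\fc^1$ be the $\lambda$-invariant chain at $z$ down to $r$ with the same restriction to $M_\lambda$. By Lemma \ref{lem:levi}, $\fc^1$ is closed down to $r$. By \eqref{eq:inv} it is compatible with $\fc^0$, hence with $\fc_r$.

Choose a rational chain $\fc'$ at $z$ with $e_{\fc'}e_\fc V\ne0$. By Corollary \ref{cor:link}, $\fc'_r$ is conjugate to $\fc^1$ under $P_{x,r}\subset P_z$. So $\rho(\fc')<r$, a contradiction.
\end{proof}

\subsection{Uniqueness} \label{sec:unique}

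\begin{prop} \label{prop:unique}
Let $\fc,\fc'$ be compatible semisimple chains at points $x\neq x'$. Then $\fc$ is fixed by a non-central cocharacter, and the cores of $\fc$ and $\fc'$ are conjugate.
\end{prop}
\begin{proof}
In an apartment containing $x$ and $x'$, choose a cocharacter on which every root has the same sign as on $x'-x$. Let $\Xi$ be its $(P_x\cap P_{x'})$-conjugacy class. There is $c>0$ such that, for $\lambda\in\Xi$,
\[
N_\lambda\cap P_{x,r-c}\subset P_{x',r},\qquad N_\lambda^-\cap P_{x',r-c}\subset P_{x,r}.
\]
Here we read $P_{x,s}$ as $P_x^+$ for $s\le0$. We also have $N_\lambda\cap P_x\subset P_{x'}^+$ and $N^-_\lambda\cap P_{x'}\subset P_x^+$.

Suppose that $\fc'_r$ is fixed by some $\lambda\in\Xi$, as is the case for large $r$. Then $\fc'_r$ is compatible with $(N_\lambda\cap P_{x',r},0)$. By Corollary \ref{cor:link}, $\fc$ is compatible with $(uN_\lambda u^{-1}\cap P_{x',r},0)$ for some $u\in P_{x'}^+$. By the Iwahori decomposition we may take $u\in N^-_\lambda$, and then $u\lambda u^{-1}\in\Xi$. Lemma \ref{lem:git}\,(1) now shows that $\fc_{r-c}$ is fixed by an element of $\Xi$.

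The same argument works with $\fc,\fc'$ exchanged and $-\lambda$ in place of $\lambda$. Repeating it, we find $\lambda\in\Xi$ which fixes $\fc$. We drop $\lambda$ from the notation.

The chain $\fc$ is compatible with the pair $\fn=((H\cap M)(N^-\cap P_x^+),\calL|_{H\cap M})$, where the local system is pulled back by the projection. By Corollary \ref{cor:link}, $\fc'$ is compatible with $u\fn$ for some $u\in P_x^+$. As $N^-\cap P_x^+$ fixes $\fn$, we may take $u\in MN\cap P_x^+\subset P_{x'}$. We replace $\fc'$ by $u^{-1}\fc'$.

Now $\fc'$ is compatible with $(N^-\cap P^+_{x'},0)$. By Lemma \ref{lem:git}\,(1), it becomes $\lambda$-invariant after conjugation by an element of $N^-\cap P_{x'}$, and this element fixes $\fn$. Then $\fc'^M$ and $\fc^M$ are compatible chains of $M$ for the same filtration, hence equal. By Lemma \ref{lem:levi}, $Q\cap M=Q'\cap M$. A maximal torus of this group is maximal in both $Q$ and $Q'$. So the cores coincide.
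\end{proof}

\subsection{Transitivity} \label{sec:trans}

\begin{prop} \label{prop:trans}
Let $\fc$ be a semisimple chain. If two open pairs $\fq_1,\fq_2$ both intertwine $\fc$, then they intertwine each other.
\end{prop}

Let $\fc$ be a chain at $x$. Choose a maximal torus $T$ of $Q$ defined over a finite field, and a cocharacter $\lambda$ of $T$ with the same centralizer $M$. Put $N=N_\lambda$ and $H_M=H\cap M$.

\begin{lem} \label{lem:walk}
If an open pair intertwines $\fc$, it has a conjugate $(K,\calM)$ such that $\calM$ agrees on $(K\cap H_MN)^\circ$ with the pullback of $\calL|_{H_M}$.
\end{lem}
\begin{proof}
We may assume that $M\ne\bG$. For $z\in x+\bbR\lambda$, let $\fc(z)$ be the $\lambda$-invariant chain at $z$ with $\fc(z)^M=\fc^M$. These chains are semisimple and pairwise compatible. Let $\fq=(K,\calM)$ be compatible with $\fc(z)$, and let $K\subset P_v^+$. We move $z$ forward along the line, conjugating $\fq$ and $v$ as we go. There are two kinds of steps.

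(a) Let $z'$ be a point of the line in the closure of the facet of $z$. Then $P_{z'}^+\subset P_z^+$. By Corollary \ref{cor:link}, $u\fq$ is compatible with $\fc(z')$ for some $u\in P_z^+$. This $u$ fixes $z$ and $z'$.

(b) Let $z'=z+\epsilon\lambda$ with $\epsilon>0$ small. Write $\bar Q$ for the image in $\bar P_z$ of the stabilizer $Q(z)$ of $\fc(z)$, and $H'$ for the group of $\fc(z')$. The group $P_z^+$ is a member of the filtration at $z'$. For $h\in H'$, both $\fc(z)$ and $h\fc(z)$ are compatible with the corresponding truncation of $\fc(z')$. By Corollary \ref{cor:link} they are $P_z^+$-conjugate. Hence the image of $H'$ in $\bar P_z$ lies in $\bar Q^\circ$, which is reductive by \eqref{eq:red}.

Two generic Borel subgroups of $\bar Q^\circ$ are opposite. So $(qKq^{-1}\cap H'P_z^+)^\circ\subset P_z^+$ for generic $q\in Q(z)^\circ$. For generic $q$ we also have $d(qv,z')\ge d(v,z')$, because distances in $\calB$ are non-decreasing in the Bruhat order. By Corollary \ref{cor:link}, $uq\fq$ is then compatible with $\fc(z')$ for some $u\in P_z^+$.

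Alternating (b) and (a), we get points $z_0,z_1,\dots$ at distances $c_j\to\infty$ from $z_0$, with bounded gaps. The conjugation made at $z_j$ fixes $z_j$ and does not decrease $d(v,z_{j+1})$. Let $d_j$ be the value of $d(v,z_j)$ on arrival at $z_j$. Then $d_j\le c_j+d_0$.

By the CAT(0) inequality for three consecutive points, $d_j^2-c_j^2$ is a convex function of $c_j$, so its slopes are bounded below. Hence, on arrival at $z_j$, the forward derivative of the convex function $d(v,\cdot)^2$ is at least $2c_j-O(1)$. It follows that the angle at $z_j$ between $v$ and the forward direction tends to $\pi$.

Take $z=z_j$ with $j$ large. By Corollary \ref{cor:link}, after a further conjugation by $P_z^+$, which does not change the angle, $\fq$ is compatible with $(H_M(N\cap P_z^+),\calL|_{H_M})$. It remains to show that $K\cap H_MN\subset P_z^+$.

Write $v=gv_0$, with $g\in P_{z+\epsilon\lambda}$ and $v_0$ in an apartment containing the line. The vector $z-v_0$ is nearly parallel to $\lambda$, so all roots in $N$ are positive on it. Thus $N^-\cap P_z^+$ fixes $v_0$, and $N\cap P^+_{v_0}\subset P_z^+$. By the Iwahori decomposition we may take $g=nm$ with $n\in N\cap P_z$ and $m\in M\cap P_z$. Let $a\in K\cap H_MN$. Then $n^{-1}an\in P^+_{mv_0}\cap H_MN$. Its component in $N$ lies in $N\cap P^+_{mv_0}\subset P_z^+$, and its component in $M$ lies in $H_M\subset P_z^+$. So $a\in P_z^+$.
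\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:trans}]
We apply Lemma \ref{lem:walk} to $\fq_1$ with $\lambda$ and to $\fq_2$ with $-\lambda$. Write $\fq_i=(K_i,\calM_i)$ for the resulting conjugates.

The chain $\fc^M$ of $M$ is semisimple, and the maximal torus $T$ of its stabilizer is central in $M$. By Proposition \ref{prop:unique}, Lemma \ref{lem:chain}\,(1) and \eqref{eq:red}, it satisfies the two assumptions of Lemma \ref{lem:link} with $\Gamma=M$. We apply that lemma to the projections $K_1\cap MN\to M$ and $K_2\cap MN^-\to M$. After conjugating $\fq_2$ by an element of $M$, we get a finite field $k'$ with the following property. If $a_1\in(K_1\cap MN)(k')$ and $a_2\in(K_2\cap MN^-)(k')$ have the same component in $M$, then $\chi_1(a_1)=\chi_2(a_2)$.

Put $t=\lambda(\varpi)^{j}$, and let $a\in K_1(k')$ satisfy $tat^{-1}\in K_2(k')$. Both groups are compact. So for large $j$ we have $a=nmn^-$ with $nm$ bounded, and both $n^-$ and $tnt^{-1}$ tend to $1$ uniformly as $j\to\infty$. For large $j$ we get
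\[
\chi_1(a)=\chi_1(nm)=\chi_2(m\cdot tn^-t^{-1})=\chi_2(tat^{-1}).
\]
By (S4), $t\fq_1$ and $\fq_2$ are compatible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:endo}]
(1) Intertwining chains have conjugate cores by Proposition \ref{prop:unique} and Lemma \ref{lem:chain}\,(1). For the converse, note that by Lemma \ref{lem:levi} the torus $T$ in the definition of the core is the Teichm\"uller torus of the split centre of $M$. So two chains with the same core are fixed by the same $T$, and they are compatible by \eqref{eq:inv}.

(2) By \eqref{eq:rat}, no chain of another endo-class occurs in $V_\fe$. Hence no rational semisimple chain occurs in $V_\fe\cap\sum_{\fe'\neq\fe}V_{\fe'}$ or in $V/\sum_\fe V_\fe$. Both vanish by Proposition \ref{prop:exist}.

(3) Let $\fc,\fq$ occur in $\pi$ and $\fc',\fq'$ in $\pi'$, with $\fc,\fc'$ semisimple. By irreducibility and \eqref{eq:rat}, $\fq$ intertwines $\fc$ and $\fq'$ intertwines $\fc'$. If $\fc$ intertwines $\fc'$, two applications of Proposition \ref{prop:trans} show that $\fq$ intertwines $\fq'$. The converse is clear.
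\end{proof}

\section{Preliminaries II} \label{sec:prelim2}
In this section $F=\bbQ_p$, $\Lambda=\overline{\bbF}_\ell$, and $b$ is basic. Let $X=\Sht_\mu$ be a single stratum.

\begin{thm} \label{thm:disjoint}
Let $\fq$ and $\fq'$ be rational pairs for $\bfG$ and $\bfG_b$. If $\chi_\fq^{-1}\boxtimes\chi_{\fq'}$ occurs in $H^*_c(X,\Lambda)$, then $\fq$ and $\fq'$ intertwine.
\end{thm}

\subsection{Framed shtukas}
We work with small v-sheaves over $C$ which are partially proper and covered by quasi-compact open subsheaves. Some of them are infinite-dimensional. On complexes which are bounded below, $Rf_!$ is defined as in \cite[\S22]{Sch}, by exhausting with quasi-compact open subsheaves and taking canonical compactifications. Base change and compatibility with composition follow from \cite[Proposition 17.6, Theorem 19.2]{Sch}, which need no hypothesis on dimension for such complexes. All our sheaves are overconvergent, so their vanishing can be checked at geometric points of rank one.

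Let $x\in\calB^\sigma$, let $\calG$ be its parahoric group scheme over $\bbZ_p$, and put $P=P_x$. Thus $P(R)=\calG(W(R))$ for a perfect ring $R$. Let $\xi$ generate the kernel of $W(\calO_{C^\flat})\to\calO_C$. For an affinoid perfectoid space $\operatorname{Spa}(R,R^+)$ over $C^\flat$ we put $\bar R=R^\circ/R^{\circ\circ}$, and we denote reduction to $\bar R$ by a bar. Let $\varphi$ be the Frobenius of the Witt vectors.

Let $\widetilde X$ be the v-sheaf associated with the functor of triples
\[
A\in\calG(W(R^\circ)[1/\xi]),\qquad t\in P(R),\qquad g\in\bfG(W(\bar R)[1/p])
\]
such that $A$ has type $\mu$ along $\xi$ and
\begin{equation} \label{eq:frame}
A=t\,\varphi(t)^{-1},\qquad\bar A=g\,b\,\varphi(g)^{-1}.
\end{equation}
The proper group $\mathbf P\colon R\mapsto P(R^\circ)$ acts by $a(A,t,g)=(aA\varphi(a)^{-1},at,\bar ag)$. The group $P^\sigma\times\bfG_b(F)$ acts by right multiplication on $t$ and $g$.

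\begin{prop} \label{prop:frame}
There is a $P^\sigma\times\bfG_b(F)$-equivariant map $\widetilde X\to X$ which is a $\mathbf P$-torsor.
\end{prop}

This is a variant of a construction of Gleason \cite{Gl}. We prove it in Appendix \ref{sec:app}.

\subsection{Proof of Theorem \ref{thm:disjoint}}
Consider the $\chi_{\fq'}$-isotypic part of $H_c^*(X,\Lambda)$ as a representation of $\bfG(F)$. By Theorem \ref{thm:endo}\,(2) and \eqref{eq:rat}, it contains $\chi_\fc^{-1}$ for a rational semisimple chain $\fc$ which intertwines $\fq$. By Proposition \ref{prop:trans} we may therefore assume that $\fq=\fc=(H,\calL)$ is a semisimple chain at $x$. Write $\fq'=(H',\calL')$.

\subsubsection*{Step 1: passage to frames}
The terms of the \v Cech nerve of the proper cover $\widetilde X\to X$ are $\mathbf P^n\times\widetilde X$. By descent and the K\"unneth formula, $\chi_\fc^{-1}\boxtimes\chi_{\fq'}$ occurs in $H^*_c(\widetilde X,\Lambda)$.

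Put $Y=\widetilde X/(H^\sigma\times H'^{\sigma_b})$. By Lang's theorem, $Y$ classifies triples $(A,tH,gH')$ such that
\[
h=t^{-1}A\varphi(t)\in H(R),\qquad h'=g^{-1}\bar A\varphi(g)b^{-1}\in H'(\bar R),
\]
and $\widetilde X\to Y$ is the product of the Lang torsors of $h$ and $h'$. Here we use that finite \'etale covers of $\operatorname{Spec}\bar R$ lift uniquely to $R^\circ$. Thus $R\Gamma_c(Y,\calF)\neq0$, where $\calF$ is the rank one local system attached to $\pm(h^*\calL-h'^*\calL')$. The common sign plays no role.

\subsubsection*{Step 2: a fibration}
A geometric point of $Y$ gives a point $gH'$ of the ind-scheme $\bG/H'$ over its residue field. The preimage in $Y$ of a closed subscheme of finite type is open, since it is locally given by finitely many conditions $|f|<1$ on points of rank one. These preimages exhaust $Y$. By excision there is a locally closed affine subscheme $Z\subset\bG/H'$ of finite type whose preimage $Y_Z$ has $R\Gamma_c(Y_Z,\calF)\ne0$.

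Embed $Z$ in the affine space $\bbA^d$. Let $Y'\subset Y_Z\times\bbA^{d,\mathrm{an}}$ be the open locus of points $(y,z)$ such that $z$ is integral and reduces to the point $gH'$ of $y$. Its fibres over $Y_Z$ are open unit polydiscs. So $Y'$ has the same compactly supported cohomology as $Y_Z\times\bbA^{d,\mathrm{an}}$, and $R\Gamma_c(Y',\calF)\neq0$.

We apply base change to the map
\[
Y'\to(P/H)^{\mathrm{an}}\times\bbA^{d,\mathrm{an}},\qquad(y,z)\mapsto(tH,z).
\]
We obtain an algebraically closed perfectoid field $C'$ over $C^\flat$, with ring of integers $\calO$ and residue field $\kappa$, and elements $t\in P(C')$ and $g\in\bfG(W(\kappa)[1/p])$, with the following property. The space
\[
Y_{t,g}=\{A\mid t^{-1}A\varphi(t)\in H,\ \ g^{-1}\bar A\varphi(g)b^{-1}\in H'\}
\]
of matrices of type $\mu$ over $C'$ satisfies $R\Gamma_c(Y_{t,g},\calF)\ne0$.

\subsubsection*{Step 3: the homotopy argument}
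The group
\[
\Gamma_{t,g}\colon R\mapsto\{a\in P(R^\circ)\mid t^{-1}at\in H(R),\ \ g^{-1}\bar ag\in H'(\bar R)\}
\]
acts on $Y_{t,g}$ by $A\mapsto aA$. This multiplies $h$ by $t^{-1}at$ and $h'$ by $g^{-1}\bar ag$. Let $\calN$ be the local system on $\Gamma_{t,g}$ attached to
\[
\pm\bigl((t^{-1}at)^*\calL-(g^{-1}\bar ag)^*\calL'\bigr).
\]
By multiplicativity, the action pulls $\calF$ back to $\calN\boxtimes\calF$.

Let $D$ be a closed polydisc with a map to $\Gamma_{t,g}$. The automorphism $(a,A)\mapsto(a,aA)$ of $D\times Y_{t,g}$ shows that the non-zero constant sheaf $H^*_c(Y_{t,g},\calF)$ on $D$ is isomorphic to its twist by $\calN$. Hence
\begin{equation} \label{eq:triv}
\text{$\calN$ is trivial on every closed polydisc mapping to $\Gamma_{t,g}$.}
\end{equation}
This property is preserved when $(t,g)$ is replaced by $(qt,\bar qg)$ with $q\in P(\calO)$.

\subsubsection*{Step 4: integrality}
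We claim that after such a replacement $t\in Q(C')$. By descending induction we may assume that $t\in Q_{r+}(C')$. Then $t$ normalizes $H_r$. So $\Gamma_{t,g}$ contains the kernel $\widehat H_r$ of $H_r(R^\circ)\to H_r(\bar R)$, and on it $\calN$ is given by $t\calL_r\in\bbA_r(C')$. Put $E=H_r/H_{r+}$, and write $t\calL_r=\calL_r+\calM$ with $\calM\in E^*(C')$. By Hensel's lemma, every local system defined over $\calO$ is trivial on $\widehat H_r$.

Suppose that $\calM\notin E^*(\calO)$. Filter $E$ by connected subgroups $E_j$ with $E_j/E_{j-1}\simeq\Ga$, and take $j$ minimal with $\calM|_{E_j}\notin E_j^*(\calO)$. The map $E_j^*(\calO)\to E_{j-1}^*(\calO)$ is surjective. So, modulo $E_j^*(\calO)$, the restriction $\calM|_{E_j}$ is the pullback of an Artin--Schreier torsor $w^p-w=cy$ on $\Ga$, with $|c|>1$.

Lift $E_j/E_{j-1}$ to a morphism of $\bar k$-schemes $\Ga\to H_r$ sending $0$ to $1$. It maps the disc $|y|\le|c|^{-1}$ into $\widehat H_r$. The torsor is non-trivial on this disc, since its reduction is the Artin--Schreier cover of the affine line. This contradicts \eqref{eq:triv}.

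Therefore $t\calL_r\in\bbA_r(\calO)$. Since $\fc$ is semisimple, the orbit $Q_{r+}/Q_r$ is closed in $\bbA_r$. Hence $t\calL_r$ is an $\calO$-point of this orbit. The orbit map is faithfully flat and $C'$ is algebraically closed, so this point lifts to $Q_{r+}(\calO)$. Thus $t\in Q_{r+}(\calO)Q_r(C')$, which proves the claim.

\subsubsection*{Step 5: conclusion}
Now $t$ fixes $(H,\calL)$. Choose a section $\kappa\to\calO$ over $\bar k$, and let $U=(H\cap gH'g^{-1})^\circ$, a group over $\kappa$. Then $U(R^\circ)\subset\Gamma_{t,g}(R)$, and $\calN$ is given there by $\calL-g\calL'\in U^*$. This local system comes from an algebraic quotient of $U$. The quotient is an affine space, and it lifts to $U$ as a scheme. A connected finite \'etale cover of an affine space over $\kappa$ stays connected over the closed unit polydisc. So \eqref{eq:triv} shows that $\calL=g\calL'$ on $U$. In other words, $\fc$ and $g\fq'$ are compatible over $\kappa$.

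Compatibility means that $\calL-g\calL'$ has non-zero compactly supported cohomology on $H\cap gH'g^{-1}$ modulo a deep congruence subgroup. This is a constructible condition on $gH'$, defined over $\bar k$. As it holds at a $\kappa$-point, it holds at a $\bar k$-point. This proves Theorem \ref{thm:disjoint}. \qed

\section{Proof of the main theorem} \label{sec:proof}

\subsection{Coefficients of characteristic zero}

\begin{prop} \label{prop:mant}
Let $F=\bbQ_p$ and let $\pi'$ be an irreducible representation of $\bfG_b(F)$. Then $\Mant_\mu(\pi')$ is an integral combination of irreducible representations of endo-class $\fe(\pi')$.
\end{prop}
\begin{proof}
Let $\fc$ be a rational semisimple chain for $\bfG$ whose endo-class is not $\fe'=\fe(\pi')$. By linear independence of characters, it suffices to show that every Hecke operator $\tau=e_\fc ge_\fc$ has trace zero on $\Mant_\mu(\pi')$.

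Put $\Lambda=W(\overline{\bbF}_\ell)$. Take the $\chi_\fc^{-1}$-isotypic part of $R\Gamma_c(\Sht_{\le\mu}/\ker\chi_\fc,\calS_\mu)\otimes\Lambda$, and let $V$ be its $\fe'$-component as a complex of representations of $\bfG_b(F)$. Then $e_\fc\Mant_\mu(\pi')$ is the Euler characteristic of $R\Hom(V,\pi')$, and $\tau$ acts through an endomorphism of $V$.

Since $V$ is compact, we may represent it by a bounded complex of finitely generated projective modules over the Hecke algebra $\mathcal H$ of $\bfG_b(F)$ with coefficients in $\Lambda$. Let $f\in\mathcal H$ represent the alternating sum of the Hattori--Stallings traces of $\tau$ on its terms. The trace that we want is $\Theta_{\pi'}(f)$.

By Theorem \ref{thm:disjoint}, applied to each stratum, and by Theorem \ref{thm:endo}\,(2), the complex $V/\ell$ is acyclic. So $V/\ell^n$ is contractible, and $f\in[\mathcal H,\mathcal H]+\ell^n\mathcal H$, for every $n$. A suitably normalized regular semisimple orbital integral maps $\mathcal H$ to $\Lambda$ and kills commutators. Hence all these orbital integrals of $f$ vanish. The Weyl integration formula gives $\Theta_{\pi'}(f)=0$.
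\end{proof}

\subsection{Proof of Theorem \ref{thm:transfer}}
Assume first that $F=\bbQ_p$. For an elliptic maximal torus $\mathbf T$, the kernel $A_{\mathbf T}$ of $X_*(\mathbf T)_{\Gamma_F}\to\pi_1(\bfG)_{\Gamma_F}$ is finite and generated by the images of the coroots. The weights of the adjoint representation $\Ad$ of $\widehat\bfG$ define an element of $\bbZ[A_{\mathbf T}]$. Its value at a character of $A_{\mathbf T}$ is a sum of $\dim\widehat\bfG$ roots of unity, and it equals $\dim\widehat\bfG$ only for the trivial character.

There are finitely many conjugacy classes of $\mathbf T$. So there is a polynomial $q$ such that $q(\Ad)$ gives the uniform probability measure on every $A_{\mathbf T}$. Choose $\mu_0$ with $b\in B(\bfG,\mu_0)$, and write
\[
(\dim r_{\mu_0})^{-1}\,r_{\mu_0}\otimes q(\Ad)=\sum_\mu c_\mu r_\mu
\]
in the complexified representation ring of $\widehat\bfG$. Every $\mu$ which occurs has the same image as $\mu_0$ in $\pi_1(\bfG)$. The weights of the left-hand side give the uniform probability measure on the coset of $A_{\mathbf T}$ which indexes the classes $\gamma'$. By Theorem \ref{thm:HKW},
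\[
\Theta^{\st}_{\pi'}=\sum_\mu\pm c_\mu\,\Theta_{\Mant_\mu(\pi')}
\]
on the elliptic set. The elliptic set is stable under the centre, so we may discard the terms whose central character is not that of $\pi'$. Proposition \ref{prop:mant} now gives the theorem for $F=\bbQ_p$.

For general $F$, we apply this to $\bfG_0=\Res_{F/\bbQ_p}\bfG$. It has the same rational points, stable classes and basic inner forms as $\bfG$. We must check that equality of endo-classes for $\bfG_0$ implies equality for $\bfG$. The group $\bfG_0(\breve\bbQ_p)$ is a product of $[k:\bbF_p]$ factors permuted by Frobenius, one of which is $\bG$. The product of the Frobenius translates of a rational pair for $\bfG$ is a rational pair for $\bfG_0$ with the same character, and similarly for $\bfG_b$. If two such products intertwine, so do their components in $\bG$. The claim follows from Theorem \ref{thm:endo}\,(3). \qed

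\subsection{Proof of Theorem \ref{thm:main}}
Fix a unitary central character. The elliptic inner product of two irreducible characters is the Euler--Poincar\'e pairing of the representations \cite[\S III.4]{SS}. By Theorem \ref{thm:endo}\,(2), characters of different endo-classes are therefore orthogonal. With Theorem \ref{thm:transfer} this proves (1).

In (2) we have $\Phi=\Phi'^{\st}$ and $\Phi'=\Phi^{\st}$. We apply Theorem \ref{thm:transfer} in both directions, viewing $\bfG$ as $(\bfG_b)_{b^{-1}}$. It shows that stable averaging respects the orthogonal decompositions by endo-classes. So $\Phi_\fe=(\Phi'_\fe)^{\st}$ and $\Phi'_\fe=(\Phi_\fe)^{\st}$, which is the assertion.

For (3), choose a $z$-embedding $\bfG\subset\bfG_z$ \cite[\S5.1]{Ka}. The centre $\mathbf Z$ of $\bfG_z$ is connected, and $\bfG_z(F)=\mathbf Z(F)\bfG(F)$. The same holds for the corresponding inner form $\bfG'_z$. Since $\mathbf Z$ is connected, $\bfG'_z=(\bfG_z)_b$ for a basic $b$. Extend the central character of $\pi$ and $\pi'$ to a unitary character of $\mathbf Z(F)$. The resulting extensions of $\pi$ and $\pi'$ are stably related.

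Let $\mathbf Z_1\subset\mathbf Z$ be a subtorus such that $\bfG\times\mathbf Z_1\to\bfG_z$ is an isogeny. Multiply $\fq$ and $\fq'$ by a deep congruence subgroup of $\mathbf Z_1(\bF)$ with the trivial local system. This gives rational pairs which occur in the two extensions. By (1) and Theorem \ref{thm:endo}\,(3), they intertwine in $\bfG_z(\bF)$. Restricting to $\bG$ gives (3). \qed

\appendix
\section{Frames for local shtukas} \label{sec:app}
We prove Proposition \ref{prop:frame}. After $\sigma$-conjugation we may assume that $b$ is decent. As $b$ is basic, we then have $\sigma_b^s=\varphi^s$ for some $s>0$. Since $X$ is partially proper, we may evaluate it on $\operatorname{Spa}(R,R^\circ)$. We use the usual subspaces $\calY_I$ of $\operatorname{Spa}W(R^\circ)$, where $0$ is the end $p=0$.

By \cite[\S23.1, \S23.3]{SW}, a point of $X$ consists of the following data:
\begin{itemize}
\item a $\calG$-torsor on $\calY_{[0,\infty)}$ with a Frobenius which is meromorphic of type $\mu$ along $\xi$;
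\item an isomorphism with the constant object $(\bfG,b\varphi)$ on $\calY_{[r,\infty)}$, for large $r$;
\item a trivialization of the associated $\calG(\bbZ_p)$-torsor.
\end{itemize}
By \cite[\S12.3, \S22.6]{SW}, the last datum is a Frobenius-invariant trivialization over $W(R)$.

\subsection*{The crystalline end}
Put $B=\varinjlim_r\calO(\calY_{[r,\infty]})$. The reduction map $B\to W(\bar R)[1/p]$ is surjective. At each stage its kernel is the closure of $W(R^{\circ\circ})[1/p]$. Hence the norm on $\calY_{[r,\infty]}$ of an element $y$ of the kernel tends to $0$ as $r\to\infty$. So $B$ is henselian along the kernel, and $\varphi^n(y)\to0$.

Let $(A,t,g)$ satisfy \eqref{eq:frame}. Lift $g$ to $g_1\in\bfG(B)$ and put $h=g_1^{-1}A\varphi(g_1)b^{-1}$. This element reduces to $1$, so the product $u=h\,\sigma_b(h)\,\sigma_b^2(h)\cdots$ converges. The lift $g_\infty=g_1u$ of $g$ satisfies $A=g_\infty b\varphi(g_\infty)^{-1}$. It is the only such lift, because a $\sigma_b$-fixed element which reduces to $1$ is trivial.

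The trivial torsor with Frobenius $A\varphi$, together with $g_\infty$ and $t$, is a point of $X$. This defines the equivariant map $\widetilde X\to X$.

\subsection*{The fibres}
Suppose that two triples give isomorphic points. Near $\infty$ the isomorphism is $g'_\infty g_\infty^{-1}$, so it extends to $\calY_{[0,\infty]}$. The ring of functions on this space is $W(R^\circ)$. Hence the two triples differ by an element of $\mathbf P(R)$, and this element is determined by $t$ and $t'$.

\subsection*{Surjectivity}
Products of points form a basis of the v-topology, so let $\operatorname{Spa}(R,R^\circ)$ be one. Given a point of $X$, extend its torsor to $\calY_{[0,\infty]}$ by gluing with the constant object. By Kedlaya \cite[Theorem 3.8]{Ked}, the result comes from a torsor on the complement of $V(p,[\pi])$ in $\operatorname{Spec}W(R^\circ)$, where $\pi$ is a pseudo-uniformizer of $R$. Every such $\calG$-torsor is trivial by \cite[Proposition 3.2.2]{PR}, which builds on Ansch\"utz's extension theorem \cite{An}.

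In a trivialization, the Frobenius is an element $A\in\calG(W(R^\circ)[1/\xi])$. The other two data give $t$ and $g_\infty$. With $g$ the reduction of $g_\infty$, the triple $(A,t,g)$ maps to the given point. \qed

\end{document}
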